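\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Divisorial contractions and the cone conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to the Morrison--Kawamata conjecture, a Calabi--Yau manifold can have infinitely many contractions only because it has infinitely many automorphisms. We show that on any projective manifold, all but finitely many $K$-nonpositive divisorial contractions give reflections preserving the intersection form. Using recent abundance and boundedness theorems, we deduce that on a Calabi--Yau manifold of any dimension, the contracted divisors form finitely many orbits under birational automorphisms.
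\end{abstract}
\maketitle

\section{Introduction}
A Fano manifold has finitely many extremal contractions. A $K3$ surface or a rational elliptic surface may have infinitely many, but only finitely many up to automorphisms. The Morrison--Kawamata conjecture asserts the same for every klt Calabi--Yau pair (see \S\ref{sect-conj}). To prove it, one has to manufacture automorphisms. Coskun and Prendergast-Smith \cite{CPS} do this for blowups of Fano manifolds of index $n-2$, using the Torelli theorem for the fibers of a $K3$ fibration. No such theorem is available for a general Calabi--Yau manifold.

In this paper, we obtain automorphisms from the contractions themselves. Let $X$ be a complex projective manifold of dimension $n\geq2$. A \emph{divisorial contraction} will mean the birational contraction of an extremal ray $R$ with $K_X\cdot R\leq0$ whose exceptional locus is a divisor $E$. It determines a reflection of $N^1(X)$, which fixes $R^\perp$ and negates $E$. On a surface, this reflection preserves the intersection form. In higher dimension it usually does not. Our first result says that this failure occurs only finitely often.

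\begin{theorem*}[\ref{thm-structure}]
All but finitely many divisorial contractions of $X$ belong to one of finitely many infinite families. For each family there is a rational decomposition $N^1(X)=U\oplus U_0$, and a rational quadratic form $q$ on $U$ of signature $(1,m-1)$ with $m\geq3$, with the following properties.
\begin{enumerate}
\item The group $O(q)$, acting trivially on $U_0$, preserves the form $x\mapsto x^n$.
\item The divisors $E$ of the family span $U$, and their reflections lie in $O(q)$.
\end{enumerate}
\end{theorem*}

Thus infinitely many divisorial contractions always come with a hyperbolic lattice. On a Calabi--Yau manifold, this lattice can take the place of the Picard lattice of a $K3$ surface. Here a \emph{Calabi--Yau manifold} is a simply connected projective manifold of dimension $n\geq3$ with $K_X\sim0$ and $H^0(X,\Omega^p_X)=0$ for $0<p<n$. We call it \emph{unfibered} if every movable nonzero effective divisor is big.

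\begin{theorem*}[\S\ref{sect-fibered}, \S\ref{sect-big}]
Let $X$ be a Calabi--Yau manifold.
\begin{enumerate}
\item The exceptional divisors of the divisorial contractions of $X$ lie in finitely many $\Bir(X)$-orbits. In particular, if there are infinitely many such contractions, then $\Bir(X)$ is infinite.
\item If $X$ is unfibered, it has finitely many divisorial contractions up to $\Aut(X)$. If moreover $n$ is odd, it has finitely many altogether.
\end{enumerate}
\end{theorem*}

This falls short of the full conjecture. We do not treat small contractions or construct a fundamental domain, and the conjecture predicts (1) with $\Aut(X)$ in place of $\Bir(X)$. The first theorem uses only classical results. The second depends on the recent preprints listed in \S\ref{sect-conj}, including the abundance theorems of \cite{OA1,OA2}.

For Calabi--Yau threefolds, finiteness theorems for several types of divisorial contraction are due to Szendr\H{o}i \cite{Sz} and Uehara \cite{Ue}. Cascini--Tasin \cite{CT} and Wilson \cite{Wi} constrain exceptional divisors on threefolds through the arithmetic of the cubic form, and Siegel's theorem enters in that circle of ideas. Lesieutre \cite{Le} studied threefolds on which an exceptional divisor has infinite orbit under an automorphism. In any dimension, finiteness for centers of codimension at least three can be read off from \cite{dCM}. The difficulty lies with centers of codimension two.

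The proof has three new ingredients: a classification of intersection forms with infinitely many reducible polars, the nefness of limits of exceptional divisors, and an effectivity theorem for classes of bounded Hodge norm. The last of these replaces the Torelli theorem. The concluding arguments adapt the Dirichlet domains of \cite{To} and the fiberwise translations of \cite{Ka}.

\subsection*{Organization of the paper}
The conjecture and the results we quote are in \S\ref{sect-conj}. We classify infinite families of contractions in \S\ref{sect-families}, and show in \S\ref{sect-nef} that they accumulate in the nef cone. A criterion for producing automorphisms is proved in \S\ref{sect-general}. Families for which $U$ contains no big class are treated in \S\ref{sect-fibered}, and the others in \S\ref{sect-big}.

\section{The Morrison--Kawamata conjecture}\label{sect-conj}
We work over $\CC$. A \emph{klt Calabi--Yau pair} is a projective klt pair $(X,\Delta)$ with $\Delta\geq0$ and $K_X+\Delta\equiv0$. An \emph{SQM} of $X$ is a birational map, an isomorphism in codimension one, to a $\QQ$-factorial projective variety. We regard the ample cone of an SQM as a subset of $N^1(X)$. Every birational automorphism of a Calabi--Yau manifold is an isomorphism in codimension one.

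\begin{conjecture}[\cite{Ka,To}]
For a $\QQ$-factorial klt Calabi--Yau pair, the automorphism group has a rational polyhedral fundamental domain on the effective nef cone, and the pseudo-automorphism group has one on the effective movable cone. There are finitely many contractions up to automorphisms.
\end{conjecture}

The conjecture is known for surface pairs \cite{To} and hyperk\"ahler manifolds \cite{AV}. Xu \cite{Xu} recently deduced it for rationally connected pairs from the existence of good minimal models. We will use the following results.

\begin{enumerate}
\item[(A)] \cite{OA1} A projective klt pair with pseudoeffective log canonical class has a good minimal model. Consequently \cite{SC}, on a Calabi--Yau manifold, a cone spanned by finitely many effective classes meets the ample cones of only finitely many SQMs.
\item[(B)] \cite{OA2} A nef $\QQ$-divisor on a Calabi--Yau manifold is semiample.
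\item[(C)] \cite[Theorem 1.3]{Xu}, with \cite{GLSW} and (A). The effective cone of a rationally connected $\QQ$-factorial klt Calabi--Yau pair is the union of the translates of a rational polyhedral cone under pseudo-automorphisms.
\item[(D)] \cite{Bi} Let $Y$ be a projective klt $n$-fold with $K_Y\sim0$, and $M$ an ample Weil divisor with $M^n\leq v$. Then $Y$ has a very ample divisor $H$ with $H^n$ and $H^{n-1}M$ bounded in terms of $n$ and $v$.
\item[(E)] \cite{Se} Let $Y$ range over the projective canonical varieties with $K_Y\sim0$ in one birational class, and $H$ over the very ample classes on $Y$ with $H^n\leq v$. The pairs $(Y,H)$ form finitely many isomorphism classes.
\item[(F)] \cite{JJZ}; see also \cite{Zh}. Fix a normal projective variety $S$ with a very ample divisor $H$. Consider contractions $f:Y\to S$, where $Y$ is a projective canonical $n$-fold with $K_Y\sim0$, carrying an $f$-ample Weil divisor of bounded volume on the general fiber. For general $H$ in its linear system, the pairs $(Y,f^*H)$ are log bounded up to isomorphism in codimension one.
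\end{enumerate}

\section{Families of divisorial contractions}\label{sect-families}
In this section $X$ is any projective manifold of dimension $n\geq 2$. Put $V=N^1(X)_\CC$ and $P(x)=x^n$, and write $\partial_e$ for the derivative in the direction $e\in V$. By the Hodge index theorem, the Hessian $H_x$ of $P$ at an ample class is nondegenerate with exactly one positive eigenvalue. In particular $\partial_eP\neq0$ for $e\neq0$.

Let $\pi:X\to X_0$ be a divisorial contraction. By the contraction theorem applied to $(X,\epsilon E)$, we have $R^\perp=\pi^*N^1(X_0)$. Let $r$ be the linear form with kernel $R^\perp$ and $r(E)=1$.

\begin{lemma}\label{lem-basic}
The form $r$ divides $\partial_EP$, and $r(E')\leq0$ for every prime divisor $E'\neq E$. If $r^2$ does not divide $\partial_EP$, then $2r$ is integral.
\end{lemma}
\begin{proof}
We have $Ex^{n-1}=0$ on $R^\perp$, and the contracted curves cover $E$. This gives the first sentence. If $r^2\nmid\partial_EP$, then $E^2x^{n-2}$ is not identically zero on $R^\perp$, so $\dim\pi(E)=n-2$. The preimage of $n-2$ general hyperplane sections of $X_0$ is a smooth surface $S$, with $E|_S$ reduced. A component $C$ of $E|_S$ has $K_S\cdot C\leq0$. Hence $0>E\cdot C\geq C^2\geq-2$.
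\end{proof}

Take the Zariski closure in $V\otimes V^*$ of the tensors $E\otimes r$. A \emph{family} is a positive-dimensional irreducible component $\cR$ of this closure. All but finitely many contractions lie in a family. A point $s\in\cR$ has the form $e_s\otimes r_s$, where
\[r_s(e_s)=1,\qquad \partial_{e_s}P=r_s\psi_s\]
for a polynomial $\psi_s$. Since $r_s$ is a factor of $\partial_{e_s}P$, the map $s\mapsto[e_s]$ has finite fibers. Let $U$ be the span of the $e_s$, let $U_0=\bigcap_s\ker r_s$, and put $m=\dim V/U_0$. Both subspaces are rational.

\begin{theorem}\label{thm-structure}
We have $V=U\oplus U_0$ and $m\geq3$. Write $x=x_1+x_0$ accordingly. There is a rational quadratic form $q$ on $U$ of signature $(1,m-1)$ such that $P$ is a polynomial in $q(x_1)$ and $x_0$. Every contraction in $\cR$ satisfies $q(E,x_1)=q(E)r(x)$, and the numbers $q(E)$ are negative and bounded.
\end{theorem}

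The proof occupies the rest of this section.

\subsection*{The dimension of $U$}
No $E$ of the family lies in the cone spanned by the others modulo $U_0$, because $r$ separates it from them. An infinite subset of a real plane cannot have this property. Therefore
\begin{equation}\label{eq-rank}
m\geq\dim U/(U\cap U_0)\geq3.
\end{equation}

Next, $r_s\nmid\psi_s$ for general $s$. Otherwise, differentiate the relation $r^2\mid\partial_eP$ along $\cR$ at a general contraction. This gives $e'\neq0$ in $\ker r=N^1(X_0)_\CC$ with $e'x^{n-1}=0$ for all $x\in \ker r$, contrary to the Hodge index theorem on $X_0$.

We use the following general position principle. Suppose an irreducible variety maps to $\PP(W)$ with spanning image. Then any list of at most $\dim W$ vectors, made of lifts of general points and at most one general derivative at each, is linearly independent. Indeed, the map remains nonconstant modulo any subspace of codimension at least two, and we induct on the number of points.

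For $x\in V$ define
\[\cD_x=\{\xi\in U:\ \partial_\xi P\text{ vanishes on }U_0+\CC x\}.\]
If $r_s(x)=0$, then $e_s\in\cD_x$.

\begin{lemma}\label{lem-dim}
We have $\dim U=m$. Let $s_1,\dots,s_{m-1}\in\cR$ be general, and let $x$ be general in $\bigcap_j\ker r_{s_j}$. Then $x$ is general in $V$, each $\psi_{s_j}(x)$ is nonzero, and the $e_{s_j}$ form a basis of $\cD_x$.
\end{lemma}
\begin{proof}
Write $e_j,r_j$ for $e_{s_j},r_{s_j}$. Primes denote derivatives along a general arc through $s_j$. By general position, $r_1,\dots,r_{m-1},r_j'$ is a basis of $(V/U_0)^*$, so $r_j'(x)\neq0$. We can therefore solve $r_{s_j(y)}(y)=0$ on the $j$th arc for all $y$ near $x$. This shows that $x$ is general in $V$. It also shows that $x$ is general in $\ker r_j$ for fixed $s_j$, so $\psi_{s_j}(x)\neq0$.

The form $H_x$ is nondegenerate on $U_0+\CC x$ for ample $x$, hence for general $x$. A vector in $\cD_x\cap(U_0+\CC x)$ lies in its radical, so is zero. Thus $\dim\cD_x\leq m-1$. If $\dim U\leq m-1$, the $e_j$ span $U$, and $\partial_EP$ vanishes at a general point, which is absurd. So $\dim U\geq m$, and the $e_j$ form a basis of $\cD_x$.

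The vector fields $\eta_j(y)=e_{s_j(y)}$ annihilate $P$ and are invariant under translation by $U_0$. The same is true of their brackets. By homogeneity of $P$,
\[[\eta_1,\eta_2](x)=\frac{r_1(e_2)}{r_1'(x)}\,e_1'-\frac{r_2(e_1)}{r_2'(x)}\,e_2'\ \in\ \cD_x.\]
The coefficients are nonzero. So the $m+1$ vectors $e_1,\dots,e_{m-1},e_1',e_2'$ are dependent, and general position gives $\dim U\leq m$.
\end{proof}

At such a point $x$, symmetry of the Hessian gives
\begin{equation}\label{eq-hess}
H_x(e_j,e_k)=r_j(e_k)\psi_{s_j}(x)=r_k(e_j)\psi_{s_k}(x).
\end{equation}

\subsection*{The quadratic form}
\begin{proposition}\label{prop-q}
There is a symmetric bilinear form $q$ on $U$ such that $q(e_s,\cdot)$ is a nonzero multiple of $r_s|_U$ for general $s$.
\end{proposition}
\begin{proof}
Suppose first that $m\geq4$. Applying \eqref{eq-hess} to three indices gives, for general $o,s,t\in\cR$,
\[r_o(e_s)\,r_s(e_t)\,r_t(e_o)=r_o(e_t)\,r_t(e_s)\,r_s(e_o).\]
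Fix $o$. Then $r_s(e_t)\,r_o(e_s)/r_s(e_o)$ is symmetric in $s,t$ and linear in $e_t$. It defines the required form.

Now let $m=3$. Here arithmetic is needed, since every smooth plane cubic has a curve of reducible polars. By \eqref{eq-rank}, $V=U\oplus U_0$. Expand $P$ in monomials on $U_0$. One of the coefficients is a form $p$ on $U$ such that $\partial_{e_s}p$ is divisible by $r_s$, but not by $r_s^2$ for general $s$. From now on we work inside $U$.

\smallskip\noindent\emph{A moving frame.}
Take a holomorphic arc in $\cR$ through a general point, such that the forms $r_s$ along it span $U^*$. Scale so that $r(e)=1$ and $r(e')=r'(e)=0$. Let $W$ be the kernel of $r$ at the initial point. The differential equation $(g_sz)'=-r'(g_sz)e$ defines isomorphisms $g_s:W\to\ker r_s$. Put $v=r'\circ g_s\in W^*$ and $c=g_s^{-1}e'\in W$, so that
\begin{equation}\label{eq-frame}
(g_sz)'=-v(z)e,\qquad e'=g_sc.
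\end{equation}
The point $[v]\in\PP(W^*)$ is not constant. Otherwise some nonzero $g_sz$ would be constant, and killed by every $r_s$.

Write $p(g_sz+ue)=\sum_jp_j(s,z)u^j$. By hypothesis $p_1=0$ and $p_2\neq0$. Differentiating in $s$ gives $p_j'=\partial_cp_{j-1}-(j+1)vp_{j+1}$. So the binary form $f=p_0$ is independent of $s$, and
\begin{equation}\label{eq-rec}
\partial_cf=2vp_2,\qquad p_2'=-3vp_3,\qquad p_3'=\partial_cp_2-4vp_4.
\end{equation}
Let $d$ be the number of distinct roots of $f$. Since $\partial_cf$ has a moving factor, $d\geq2$.

\smallskip\noindent\emph{The case $d=2$.}
Choose the arc Zariski dense in $\cR$, and write $f=z_1^az_2^b$. The first equation of \eqref{eq-rec} gives
\[2p_2=\nu z_1^{a-1}z_2^{b-1},\qquad \nu v=ac_1z_2+bc_2z_1\]
for a function $\nu(s)$. By the second, $\nu$ is a nonzero constant and $p_3=0$. By the third, $v$ divides $(a-1)c_1z_2+(b-1)c_2z_1$. Hence $a=b$.

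The form $az_1z_2+\frac\nu2u^2$ is then killed by $u\partial_c-v\partial_u$. By \eqref{eq-frame}, it defines a quadratic form on $U$ that is independent of $s$. For this form, the orthogonal complement of $e_s$ is $\ker r_s$, as required.

\smallskip\noindent\emph{The case $d\geq3$ does not occur.}
The polar map $w\mapsto[\nabla f(w)]$ is a self-map of $\PP^1$ of degree $d-1\geq2$. It is unramified at the roots of $f$: in a suitable coordinate it is $z\mapsto z-(\deg f)f(z)/f'(z)$, with derivative $1-(\deg f)/a$ at a root of multiplicity $a$. So its ramification locus $Z$ has at least two points, and $f$ vanishes at none of them.

Let $w(s)$ span $\ker v$, extended across the zeros of $v$. We claim that $[w(s)]$ never lies in $Z$. Consider the symmetric polynomial
\[B(w,z)=\det(\nabla f(w),\nabla f(z))/\det(w,z).\]
The first equation of \eqref{eq-rec} gives $\partial_cf(w)=0$, and then $p_2=\nu B(w,\cdot)$ for a meromorphic function $\nu(s)$. The second gives $p_2'(w)=0$. By symmetry of $B$, this says that $\nu^2B(w,w)$ is constant. The constant is nonzero, because $B(w,w)$ is a nonzero multiple of the Hessian of $f$ and $[w]$ moves. If $[w(s)]\in Z$, then $B(w,\cdot)\neq0$, so $\nu$ is regular at $s$, whereas $B(w,w)=0$. This proves the claim.

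If $v=0$ at a point, then $c=0$ there by \eqref{eq-rec}. So the tangent space of $\cR$ at a general point injects into $W^*$. If $\dim\cR\geq2$, we could choose an arc starting with $[w]\in Z$. Hence $\cR$ is a curve.

By Lemma \ref{lem-basic}, the affine curve $\cR$ has infinitely many half-integral points. By Siegel's theorem, its normalization is $\CC$ or $\CC^*$. Continue the frame along this normalization. Its monodromy is finite, because $f$ has a finite stabilizer in $\mathrm{GL}(W)$ and the determinant of the frame is constant by \eqref{eq-frame}. The frame is also algebraic, since $g_s$ is one of finitely many isomorphisms $W\to\ker r_s$ with $p\circ g_s=f$. So it is regular on a finite \'etale cover, which is again $\CC$ or $\CC^*$.

On this cover, $[w]$ is nonconstant and omits $Z$. So the cover is $\CC^*$, and both $0$ and $\infty$ map into $Z$. Use a coordinate $\zeta$ and the derivation $\zeta\,d/d\zeta$. Then $v$ and $c$ are Laurent polynomials. Let $\deg$ denote the highest exponent, and let a bar denote the leading coefficient. Since $v\otimes c$ is nonconstant, we may assume $\deg v+\deg c>0$, inverting $\zeta$ if necessary. We have $\bar v(w(\infty))=0$, $\partial_{\bar c}f(w(\infty))=0$ and $f(w(\infty))\neq0$. By Euler's formula, $\bar v(\bar c)\neq0$.

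For $0\neq\theta\in U^*$, put $\alpha=\theta\circ g_s$ and $\beta=\theta(e)$. Both are nonzero, and $\alpha'=-\beta v$, $\beta'=\alpha(c)$. Therefore
\[\deg\alpha(c)\leq\deg\beta\leq\deg\alpha-\deg v<\deg\alpha+\deg c,\]
so $\bar\alpha(\bar c)=0$. If $\deg\alpha\neq0$, then $\bar\alpha$ is proportional to $\bar v$, which is impossible. So $\deg\alpha=0$ for every $\theta\neq0$. Taking the constant term of $\alpha$ embeds the three-dimensional space $U^*$ in the line $\bar c^\perp$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-structure}]
The form $q$ of Proposition \ref{prop-q} is unique up to a scalar, so we may take it rational. The identity $q(e_s,\cdot)=q(e_s)r_s|_U$ holds on all of $\cR$. By \eqref{eq-hess}, the ratio $\psi_{s_j}(x)/q(e_j)$ is independent of $j$. So $H_x$ and $q$ are proportional on $\cD_x$.

For a general ample $x$, we have $\cD_x=\{\xi\in U:\xi x^{n-1}=0\}$, and $H_x$ is negative definite there. Choose the sign of $q$ so that it is negative definite on this hyperplane. If $q$ were negative semidefinite, Lemma \ref{lem-basic} would give infinitely many nonzero vectors in a Euclidean space with pairwise nonpositive products, which is impossible. Hence $q$ has signature $(1,m-1)$. Its radical contains $U\cap U_0$, so $V=U\oplus U_0$. Nondegeneracy also gives $q(e_s)\neq0$ for every $s$.

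By Lemma \ref{lem-dim}, $\cD_x$ is the $q$-orthogonal complement of $x_1$ for general $x$. Thus $\mathfrak{so}(q)$ annihilates $P$, and $P$ is a polynomial in $q(x_1)$ and $x_0$. In particular, for an ample class $A$,
\begin{equation}\label{eq-degree}
\xi A^{n-1}=\lambda\,q(A_1,\xi)\qquad(\xi\in U)
\end{equation}
with $\lambda\neq0$. The Hodge index theorem gives $q(A_1)>0$.

Suppose $q(E)>0$, and let $E'$ be any other divisor of the family. Then $q(E,E')\leq0$ by Lemma \ref{lem-basic}. By \eqref{eq-degree}, effective classes of positive square lie in one half of the positive cone. So $q(E')<0$, and Lemma \ref{lem-basic} gives $q(E,E')\geq0$. Thus $E$ is orthogonal to a spanning set, which is absurd. Hence $q(E)<0$, and $\lambda>0$ because $r(A)<0$.

Finally, $\partial_EP/r$ is a nonzero $O(q)$-invariant polynomial, so it is not divisible by $r$. Thus $2r$ is integral. Since $1/q(E)$ is the value at $r$ of the rational form dual to $q$, it has bounded denominator. So $q(E)$ is bounded.
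\end{proof}

\section{The nef cone}\label{sect-nef}
Here again $X$ is any projective manifold. The proof below uses the gap argument of \cite{EKL}. For multiplier ideals we refer to \cite[Chapter 9]{La}.

\begin{theorem}\label{thm-nef}
Let $E_i$ be the divisors of a sequence of distinct divisorial contractions $\pi_i$. Let $A$ be very ample, and put $d_i=E_iA^{n-1}$. If $E_i/d_i$ converges to $D$, then $D$ is nef.
\end{theorem}
\begin{proof}
The class of $E_i$ determines $\pi_i$ up to finitely many choices, so $d_i\to\infty$. Suppose $D\cdot C<0$ for a curve $C$. For $M$ large, there is a divisor $B$ with $B\cdot C<0$ such that $B-K_X-(n+1)A-MD$ is ample. For large $i$, the sheaf $\OO(B)\otimes\cJ(ME_i/d_i)$ is globally generated. So this multiplier ideal vanishes along $C$.

Put $c_j=(n+1)^jM/d_i$ for $0\leq j\leq n$, and let $T_j$ be the subscheme defined by $\cJ(c_jE_i)$. These subschemes are nonempty and increasing. Comparing dimensions, we find a subvariety $Y_i$ that is a component of both $T_{j-1}$ and $T_j$ for some $j$. The classes $c_jE_i$ are bounded, so $T_j$ is cut out by sections of a line bundle independent of $i$. Hence the $Y_i$ have bounded degree, and only finitely many polynomials $x\mapsto Y_i\cdot x^{\dim Y_i}$ occur. If $\pi_i|_{Y_i}$ is not generically finite, then $r_i$ divides this nonzero polynomial. So $\pi_i|_{Y_i}$ is generically finite for large $i$.

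Let $y\in Y_i$ be general. Then $\operatorname{mult}_y(c_{j-1}E_i)\geq1$, so $\operatorname{mult}_y(c_jE_i)\geq n+1$, and $\cJ(c_jE_i)\subset\mathfrak m_y^2$. Since $-K_X-c_jE_i$ is $\pi_i$-ample, Nadel vanishing shows that $\pi_{i*}\OO_X\to\pi_{i*}\OO_{T_j}$ is surjective. The point $y$ is isolated in its fiber in $T_j$. By Zariski's main theorem, $\pi_i|_{T_j}$ is an embedding near $y$.

But $T_j$ contains the first-order neighborhood of $y$, so $d\pi_i$ is injective at $y$. This is impossible at a point of $E_i$.
\end{proof}

\section{Generalities on effective classes and automorphisms}\label{sect-general}
Let $L$ be an ample class on a projective manifold $X$ of dimension $n\geq3$. Put
\[\langle x,y\rangle=xyL^{n-2}/L^n,\qquad |x|_L^2=2\langle x,L\rangle^2-\langle x,x\rangle.\]
By the Hodge index theorem, $|\cdot|_L$ is a Euclidean norm. It depends only on $L$ and $P$.

\subsection{Effective classes of bounded norm}
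\begin{theorem}\label{thm-wide}
There is a constant $C_n$, depending only on $n$, such that every $x\in N^1(X)_\RR$ is a difference of two pseudoeffective classes of norm at most $C_n|x|_L$.
\end{theorem}
\begin{proof}
By continuity and scaling, it suffices to treat rational $L$ and $x$ with $\langle x,L\rangle=0$ and $|x|_L\leq1$. Fix an effective $\QQ$-divisor in each big rational class. Let $H=aL$ be very ample, and let $X=X_n\supset\dots\supset X_2=S$ be cut out by very general members of $|H|$. The components of the chosen divisors restrict to distinct integral curves on $S$.

\smallskip\noindent\emph{Claim.} There is $c=c(n)\geq1$ with the following property. If $x$ is as above, $s\geq c$ is rational, and $2sL-x$ is nef on $S$, then $sL+x$ is big on $X$.

\smallskip
Write $\chi_1=h^0-h^1$. For a divisor $B$, the restriction sequence gives
\[\chi_1(X_j,B)\geq\chi_1(X_j,B-H)+\chi_1(X_{j-1},B).\]
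For $j\geq2$, we have $\chi_1(X_j,B-lH)=0$ when $l$ is large. Summing,
\[h^0(X,B)\geq\sum_{l\geq0}\binom{l+n-3}{n-3}\chi_1(S,B-lH).\]
Take $B=k(sL+x)$, so that $B-lH=k(x-uL)$ with $u=la/k-s$. The terms with $u>2s$ vanish by Kodaira's theorem.

For the other terms, put $\kappa=k^2(L|_S)^2/2$. Riemann--Roch gives $\chi\geq\kappa(u^2-1)-O(k)$. Serre duality and repeated restriction to a curve in $|H|_S|$ give $h^2\leq\kappa\max(u,0)^2+O(k)$. Both error terms are uniform in $u$. Hence $sL+x$ is big provided that
\[\int_{-s}^{2s}(u+s)^{n-3}\bigl(\min(u,0)^2-1\bigr)\,du>0.\]
This holds for large $s$, which proves the claim.

Choose $s_0=2^Jc$ with $2s_0L-x$ ample, and put $s_j=2^{-j}s_0$ and $x^{(0)}=x$. Suppose $j\leq J$, the class $x^{(j)}$ is orthogonal to $L$ and has norm at most one, and $2s_jL-x^{(j)}$ is nef on $S$. By the claim, $s_jL+x^{(j)}$ is big. By the choice of $S$, the negative part of its Zariski decomposition on $S$ is the restriction of an effective $\QQ$-divisor $N_j$ on $X$. Put $\delta_j=\langle N_j,L\rangle\in[0,s_j]$, and define $x^{(j+1)}\perp L$ by
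\[s_jL+x^{(j)}-N_j=(s_j-\delta_j)L-x^{(j+1)}.\]
Then $2s_{j+1}L-x^{(j+1)}$ is nef on $S$. Passing to the positive part does not decrease the square, so
\[|x^{(j+1)}|_L^2+\delta_j(2s_j-\delta_j)\leq|x^{(j)}|_L^2\leq1.\]
The induction therefore continues, and $\delta_j\leq1/s_j$.

We have $x^{(j)}=-x^{(j+1)}+N_j-\delta_jL$, with $\sum\delta_j\leq2$, and $cL+x^{(J)}$ is big. So $x\equiv G_1-G_2$ for effective $\QQ$-divisors with $\langle G_i,L\rangle$ bounded in terms of $n$. Cancel their common components. Then $\langle G_1,G_2\rangle\geq0$, so $\langle G_1,G_1\rangle+\langle G_2,G_2\rangle\geq-1$. Since $\langle G_i,G_i\rangle\leq\langle G_i,L\rangle^2$, both norms are bounded.
\end{proof}

\subsection{Producing automorphisms}
\begin{corollary}\label{cor-aut}
Let $X$ be a Calabi--Yau manifold, and let $L_k$ be ample classes whose volumes are bounded above and away from zero. Suppose that $N^1(X)_\RR$ has bases of integral classes whose $L_k$-norms are bounded independently of $k$. Then, along a subsequence, there are $\sigma_k\in\Aut(X)$ such that $\sigma_k^*L_k$ is bounded.
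\end{corollary}
\begin{proof}
By Theorem \ref{thm-wide}, write the basis vectors as $G_j-G_j'$, with $G_j$ and $G_j'$ pseudoeffective of bounded norm. For suitable $t_j\in[0,1)$, the class
\[M_k=2L_k+\sum_j\bigl(t_jG_j+(1-t_j)G_j'\bigr)\]
is integral. The difference $M_k-L_k$ is big, and $\vol(M_k)\leq\langle M_k,L_k\rangle^nL_k^n$ is bounded.

Let $\phi_k:X\dashrightarrow Y_k$ be the ample model of $M_k$ \cite{BCHM}, and let $H_k$ be given by (D). An effective divisor of bounded degree is dominated by a bounded multiple of a hyperplane class. So $CH_k-\phi_{k*}L_k$ is effective for a fixed $C$. Since $L_k$ is nef, the negativity lemma shows that $C\phi_k^*H_k-L_k$ is effective.

By (E), we may assume that the pairs $(Y_k,H_k)$ are all isomorphic. This gives $\tau_k\in\Bir(X)$ such that $\tau_k^*L_k$ is bounded. The volumes are bounded below, so these classes lie in a compact subset of the big cone. By (A), we may assume that they are all ample on one SQM. Then $\sigma_k=\tau_k\tau_1^{-1}$ is an automorphism with the required property.
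\end{proof}

\section{The fibered case}\label{sect-fibered}
From now on, $X$ is a Calabi--Yau manifold and $\cR$ is a family as in Theorem \ref{thm-structure}.

\begin{theorem}\label{thm-fibered}
If $U$ contains no big class, then $X$ is not unfibered, and the divisors of $\cR$ lie in finitely many $\Bir(X)$-orbits.
\end{theorem}
\begin{proof}
Let $B$ be a sum of $m+1$ distinct divisors of $\cR$ that span $U$. They satisfy a linear relation, so $0<\kappa(B)<n$. This proves the first assertion.

By (A), there is a good minimal model $X\dashrightarrow X'$ of $(X,\epsilon B)$, with fibration $X'\to S$. Every divisor of $\cR$ is dominated by a multiple of $B$ up to linear equivalence, so it is vertical over $S$. The variety $S$ is rationally connected \cite[Theorem 14]{KL}.

The valuation of a vertical prime divisor of $X$ restricts to a divisorial valuation of $\CC(S)$. Finitely many of these are exceptional over $S$, and the discriminant has nonnegative coefficient along each. Apply Ambro's canonical bundle formula \cite{Am} on a model containing them. We obtain a klt Calabi--Yau pair $(S,\Delta)$ for which they have log discrepancy at most one. Extracting exactly these divisors \cite[Corollary 1.4.3]{BCHM}, we replace $S$ by a $\QQ$-factorial model. The map $f:X\dashrightarrow S$ then has the following property.
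\begin{enumerate}
\item[$(*)$] The images of the vertical prime divisors of $X$ are exactly the prime divisors of $S$.
\end{enumerate}

Suppose that $E_i$ is an infinite sequence of divisors of $\cR$ in distinct orbits. After discarding finitely many, $E_i$ is the only divisor over its image $G_i$. Since $\kappa(E_i)=0$, we have $\kappa(G_i)=0$. By (C), the class of each $G_i$ is a translate of a nonnegative rational combination of finitely many fixed prime divisors. So $G_i$ is a translate of one of them. Passing to a subsequence, we get pseudo-automorphisms $\gamma_i$ of $S$ carrying $G_i$ to a fixed divisor $G$.

Put $f_i=\gamma_i\circ f$, which also satisfies $(*)$. Choose $H$ very ample on $S$ with $H-G$ effective. Then $f_i^*H$ is movable, and $f_i^*H-E_i$ is effective. A rational function on $X$ with no horizontal poles comes from $S$, so $(*)$ gives
\[H^0(X,kf_i^*H)=H^0(S,kH)\qquad(k\geq0).\]
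By (A), $f_i$ is therefore a morphism on some SQM of $X$. Let $Y_i\to S$ be the relative ample model of the transform of a fixed ample divisor $A$ on $X$. Then $Y_i$ is canonical and isomorphic to $X$ in codimension one. The volume of $A$ on its general fiber is independent of $i$.

By (F), $X$ is isomorphic in codimension one to projective varieties $Y_i'$ of bounded degree, on which $E_i$ has bounded degree. By (E), these form finitely many polarized isomorphism classes. Each carries finitely many rigid prime divisors of bounded degree, because such divisors are isolated points of a Chow variety. So two of the $E_i$ lie in the same orbit, a contradiction.
\end{proof}

\section{The big case}\label{sect-big}
The next theorem, together with Theorem \ref{thm-fibered}, proves the second theorem of the introduction.

\begin{theorem}\label{thm-big}
If $U$ contains a big class, then $n$ is even, and the contractions of $\cR$ lie in finitely many $\Aut(X)$-orbits.
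\end{theorem}

Fix a rational ample class $A$. Let $E_i$ be distinct divisors of $\cR$ whose rays converge to the ray of a class $D$. By Theorems \ref{thm-structure} and \ref{thm-nef}, $D$ is nef and $q(D)=0$. Put $\ell(x)=q(x_1,D)$, so that $\ell(A)>0$. Write
\[P(x)=\sum_{j=0}^gq(x_1)^jP_j(x_0),\qquad P_g\neq0,\quad 1\leq g\leq n/2.\]
Expanding $P(x+sD)$ shows that $D^{g+1}x^{n-g-1}=0$ for all $x$, and that
\begin{equation}\label{eq-Phi}
\Phi(x):=D^gx^{n-g}=c\,\ell(x)^gP_g(x_0),\qquad c>0.
\end{equation}
Since $D$ is nef and $\Phi\neq0$, we have $\Phi(A)>0$.

We will show that $n=2g$ for any such sequence. For the finiteness statement, let $\Gamma\subset\Aut(X)$ be the stabilizer of $\cR$. It has finite index, and it preserves $U$, $U_0$ and $q$. If there were infinitely many orbits, we could choose the $E_i$ so that
\begin{equation}\label{eq-min}
\sigma^*E_i\cdot A^{n-1}\geq E_i\cdot A^{n-1}\qquad\text{for all }\sigma\in\Gamma.
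\end{equation}
We will show that this is impossible.

\subsection{Irrational limits}
Suppose that the ray of $D$ is irrational.

\begin{lemma}
We have $n=2g$.
\end{lemma}
\begin{proof}
The smallest rational subspace containing $D$ is not orthogonal to $D$, since otherwise $D$ would span its radical. Choose $h\in U$ in this subspace with $\ell(h)>0$. Every curve orthogonal to $D$ is orthogonal to $h$.

Let $T$ be the open convex cone of classes $y$ such that $D+ty$ is ample for small $t>0$. We claim that $y_s=A+sh$ lies in $T$ for all $s\geq0$. If not, let $s_0$ be the first value for which this fails. By \eqref{eq-Phi}, $\Phi(y_s)\geq\Phi(A)$. For $s<s_0$ and $L=D+ty_s$,
\[\lim_{t\to0}\frac{L^n}{t\,nL^{n-1}A}=\frac{\Phi(y_s)}{\partial_A\Phi(y_s)}>2\epsilon,\]
with $\epsilon\in(0,1)$ independent of $s$. By Siu's inequality \cite[Theorem 2.2.15]{La}, $D+t(y_s-2\epsilon A)$ is big for small $t$. Taking $s$ close to $s_0$, we find $t>0$ such that $B=D+t(y_{s_0}-\epsilon A)$ is big.

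By the cone theorem, there are finitely many $B$-negative extremal rays, each spanned by a curve $C$. If $D\cdot C=0$, then $B\cdot C=t(1-\epsilon)A\cdot C>0$. So $D$ is positive on these rays, and $B+MD$ is nef for large $M$. Hence $y_{s_0}\in T$, which proves the claim.

For $y\in T$, the differential $d\Phi_y$ is a limit of positive multiples of $(D+ty)^{n-1}$. It is therefore nonnegative on pseudoeffective classes. As $s\to\infty$, the form $(d\log\Phi)_{y_s}$ converges to $(d\log P_g)_{A_0}$, which vanishes on $U$. As $U$ contains a big class, this limit is zero. By Euler's formula, $n-2g=\deg P_g=0$.
\end{proof}

Put $L_t=t^{-1}D+tA$. As $t\to0$, its $U_0$-component tends to zero. Its $U$-component has square tending to $2\ell(A)$, and follows a geodesic towards $D$ in the hyperbolic space of $q$.

The integral orthogonal group of $q$ has finite covolume, and its cusps are rational. So the geodesic returns infinitely often to a compact subset of the quotient. We obtain $t_k\to0$ and integral $\gamma_k\in O(q)$ such that $\gamma_k^{-1}L_{t_k}$ converges to a class $L_\infty\in U$. Since $n=2g$, we have $P(L_\infty)=P_g\,q(L_\infty)^g>0$.

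Take an integral basis of $U$ and one of $U_0$, and apply $\gamma_k$. Because $\gamma_k$ preserves $P$, the resulting bases have bounded $L_{t_k}$-norm, and $L_{t_k}^n\to P(L_\infty)$. Corollary \ref{cor-aut} gives automorphisms $\sigma_k$ with $\sigma_k^*L_{t_k}$ bounded. As $\Gamma$ has finite index, we may take $\sigma_k\in\Gamma$. Then $\sigma_k^*D\to0$. This contradicts the limit of \eqref{eq-min}.

\subsection{Rational limits}
Now suppose that $D$ is rational, and scale $A$ so that $\ell(A)=1$. By (B), $D$ defines a fibration $f:X\to Y$ with $\dim Y=g$. Its general fiber $F$ has dimension $d=n-g$ and trivial canonical class. The form $(x|_F)^d$ is a positive multiple of $\Phi(x)$. By \eqref{eq-Phi} and the Hodge index theorem, $U\cap\ker\ell$ restricts to zero on $F$.

Let $\cV\subset N^1(X)_\RR$ be the span of the vertical prime divisors, and put $(x,y)=xyD^{g-1}A^{d-1}$. For $v\in\cV$, we have $(v,D)=0$, and $v+MD$ is represented by an effective vertical divisor for large $M$. Hence
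\begin{equation}\label{eq-vert}
\text{if $v\in\cV$ and $(v,G)\geq0$ for every vertical prime $G$, then $(v,v)\geq0$.}
\end{equation}

Choose a rational isotropic $D'\in U$ with $\ell(D')=1$. Write $E_i=a_iD+y_i+b_iD'$, with $y_i$ orthogonal to $D$ and $D'$. The numbers $b_i=\ell(E_i)=q(E_i)r_i(D)$ are nonnegative and have bounded denominators. Only finitely many vanish, since $q$ is negative semidefinite on $D^\perp$ and $q(E_i,E_j)\geq0$ for $i\neq j$. Discard those. Since $a_i/b_i\to\infty$ and $-q(y_i)\geq2a_ib_i$,
\begin{equation}\label{eq-far}
-q(y_i/b_i)\longrightarrow\infty.
\end{equation}

\begin{lemma}
We have $n=2g$, and $F$ is an abelian variety.
\end{lemma}
\begin{proof}
Let $k=h^1(\OO_F)$, and let $y$ be a limit point of $y_i/\sqrt{-q(y_i)}$. For a vertical prime $G$ and large $i$, we have $(E_i,G)\geq0$. So $(y,G)\geq0$ by \eqref{eq-far}. On the other hand, the coefficient of $s^{g-1}u^2$ in $P(A+sD+uy)$ is a positive multiple of $q(y)$, so $(y,y)<0$. By \eqref{eq-vert}, $y\notin\cV$. Since $y$ is numerically trivial on $F$, it follows that $k>0$.

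The group $T=\Aut^0(F)$ is an abelian variety, isogenous to the Albanese variety of $F$. If $F'$ is an Albanese fiber, then $T\times F'\to F$ is a finite \'etale Galois cover \cite{Be}. Its group acts trivially on $H^1(T)$ and has no invariants in $H^1(F')$. So a class pulled back from $F$ has no mixed K\"unneth component, and
\[\ell(x)^gP_g(x_0)=c'\,(x|_T)^k\,(x|_{F'})^{d-k},\qquad c'>0.\]

The space $U$ contains a big class and restricts to the line spanned by the effective class $D'|_F$. So $D'$ is big on $T$ and on $F'$. Every nonconstant factor of $P_g(x_0)$ vanishes at $D'$. Hence $(x|_T)^k$ is proportional to $\ell^k$, and $(x|_{F'})^{d-k}$ is proportional to $\ell^{g-k}P_g$.

The Albanese map of the generic fiber provides a divisor $\Theta$ on $X$ that is ample on $T$ and trivial on $F'$. Then $\ell(\Theta)\neq0$, while $\ell^{g-k}P_g$ is invariant under translation by multiples of $\Theta$. So $g=k$. Now $(x|_{F'})^{d-k}$ is also invariant under translation by multiples of $D'$, which is big on $F'$. This forces $d=k$.
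\end{proof}

Thus $P_g$ is a positive constant, and $\ker\ell$ is the space of classes trivial on $F$. Extend $q$ to the $\Gamma$-invariant quadratic form
\[\tilde q(x)=q(x_1)+P_{g-1}(x_0)/(gP_g).\]
Expanding $P(x+sD)$ shows that $D^{g-1}x^{g+1}$ is a positive multiple of $\ell(x)^{g-1}\tilde q(x)$. So $\tilde q\geq0$ on nef classes. It also follows that $(x,x)$ is a positive multiple of $\tilde q(x)$ on $\ker\ell$. By the Hodge index theorem, $\|x\|^2=-\tilde q(x)$ defines a seminorm on $\ker \ell$. On the affine hyperplane $\mathcal H=\{\ell=1\}$,
\begin{equation}\label{eq-dist}
\|x-y\|^2=2\tilde q(x,y)-\tilde q(x)-\tilde q(y).
\end{equation}

Put $e_i=E_i/b_i\in\mathcal H$. By \eqref{eq-far}, $\|e_i-A\|\to\infty$. Let $L_i\in\mathcal H$ be the pullback of an ample class under the $i$th contraction. Then $\tilde q(L_i,e_i)=0$, so $\|L_i-e_i\|^2\leq-q(e_i)$ is bounded. The class $z_i=(A+L_i)/2$ is ample, and
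\begin{equation}\label{eq-half}
\|z_i-e_i\|\leq\tfrac12\|e_i-A\|+O(1).
\end{equation}

\begin{lemma}
Along a subsequence, there are $\sigma_i\in\Gamma$ over $Y$ such that $\|\sigma_i^*z_i-A\|$ is bounded.
\end{lemma}
\begin{proof}
Translations $\tau$ of the generic fiber $X_\eta$ are birational automorphisms of $X$. They act trivially on $\Pic^0(X_\eta)$, so they act on $\mathcal H/\cV$ by translations. For an ample line bundle $A'$ proportional to $A$, the map $\tau\mapsto\tau^*A'-A'$ is an isogeny $\Aut^0(X_\eta)\to\Pic^0(X_\eta)$. Hence the translation vectors span $\ker\ell/\cV$. So there are a rational polytope $\Pi\subset\mathcal H$ and translations $\tau_i$ with $\tau_i^*z_i\in\Pi+\cV$.

The classes in $\Pi$ are big over $Y$. So after adding large multiples of $D$, the $\tau_i^*z_i$ lie in a fixed cone spanned by finitely many effective classes. By (A), we may assume that they are all ample on one SQM. Then the maps $\tau_i\tau_j^{-1}$ are automorphisms. Passing to a further subsequence, we may assume that $\sigma_i=\tau_i\tau_1^{-1}$ lies in $\Gamma$.

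Write $\sigma_i^*z_i=w_i+v_i$, with $w_i$ bounded and $v_i\in\cV$. Since $\sigma_i^*z_i$ is ample, $(w_i+v_i,G)\geq0$ for every vertical prime $G$. If $\|v_i\|$ were unbounded, a limit of $v_i/\|v_i\|$ modulo the null space of the seminorm would violate \eqref{eq-vert}.
\end{proof}

The maps $\sigma_i^*$ are isometries of $\mathcal H$. By \eqref{eq-half}, for large $i$,
\[\|\sigma_i^*e_i-A\|\leq\tfrac12\|e_i-A\|+O(1)<\|e_i-A\|.\]
By \eqref{eq-dist} and \eqref{eq-degree}, $\sigma_i^*E_i$ has smaller degree than $E_i$. This contradicts \eqref{eq-min} and completes the proof of Theorem \ref{thm-big}. \qed

\end{document}
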